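\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\dR}{\mathbb{R}}\newcommand{\dC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\dd}{\mathrm{d}}\newcommand{\ee}{\mathrm{e}}\newcommand{\ii}{\mathrm{i}}
\newcommand{\ind}{\mathbf{1}}\newcommand{\Cc}{C_{\mathrm{c}}^\infty}
\newcommand{\wpl}{\omega_{\mathrm{p}}}
\newcommand{\lo}{\mathrm{long}}\newcommand{\sh}{\mathrm{short}}
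\newcommand{\md}{\mathrm{mid}}\newcommand{\co}{\mathrm{core}}
\DeclareMathOperator{\dv}{div}

\title[Jellium droplets under shifts]{Jellium droplets under shifts:\\
surface plasmons from the Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We consider the ground state of $N$ electrons with Coulomb interaction in a
  neutralizing background of fixed density and arbitrary shape. Classical
  electrodynamics predicts that such a body resonates at frequencies set by its
  shape, the surface plasmons of Mie and Ritchie. We derive this prediction from
  the many-body Schr\"odinger equation as $N\to\infty$, at every density. We start
  from the solvable case of a quadratic confinement, where the cloud can be shifted
  rigidly. For a general body we use shifts that vary slowly in space, and the main
  work is to prove that the stress they create carries no oscillator strength. The
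  response of the droplet then converges to that of the Drude model, with a rate for
  the resonances of a smooth body. Finally, we prove that the resonances are
  quantized: shifted ground states evolve as coherent states of a free Bose field.
\end{abstract}

\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}\label{sec:intro}

We first describe the model, then review what is expected and what is known, and
finally outline the approach. The jellium droplet is the standard model of a metallic
particle~\cite{Brack}. Fix a bounded measurable function $b\geq0$ on $\dR^3$, with
compact support and $\int b=1$. The main example is
\begin{equation}\label{eq:body}
  b=\varrho\ind_D,\qquad \wpl^2=4\pi\varrho,
\end{equation}
where $D$ is the shape of the body, $\varrho=1/|D|$ its density and $\wpl$ its plasma
frequency. For $N\geq2$ we set $L=N^{1/3}$ and $b_L=b(\cdot/L)$, so that the background
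$b_L$ has charge $N$ and its density does not depend on $N$. With $v(x)=1/|x|$,
$\phi=v*b_L$ and $p_j=-\ii\nabla_j$, the Hamiltonian in atomic units is
\begin{equation}\label{eq:H}
  H=\frac12\sum_{j=1}^Np_j^2+V,\qquad
  V=\sum_{i<j}v(x_i-x_j)-\sum_{j=1}^N\phi(x_j)+\frac12\int\phi\,b_L .
\end{equation}
It acts on $\cH_N=\bigwedge^NL^2(\dR^3;\dC^2)$ and is self-adjoint on the Sobolev space
$H^2$. Let $E$ be the bottom of its spectrum and $K=H-E$. Since the system is neutral,
Zhislin's argument~\cite{Zhislin} shows that $E$ is an eigenvalue below the essential
spectrum. We denote by $\Omega$ any normalized ground state. We assume nothing about its
uniqueness, its symmetries, or whether it is liquid or crystalline.

The droplet is probed through linear statistics. Let $\cC$ be the space of bounded
continuous $f:\dR^3\to\dR$ with $\nabla f\in L^2\cap L^5$. For $f\in\cC$ we set
\[
  f_N=L^{-1/2}f(\cdot/L),\qquad Q(f)=\sum_{j=1}^Nf_N(x_j),\qquad
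  \Phi(f)=(2K)^{1/2}Q(f)\Omega .
\]
The spectral measure $\mu_{N,f}$ of $K$ in the vector $\Phi(f)$ is the
\emph{distribution of oscillator strength}. It is the absorption spectrum of the
droplet under the external potential $f_N$. Its mass is given by the
Thomas--Reiche--Kuhn sum rule
\begin{equation}\label{eq:TRK}
  \|\Phi(f)\|^2=\Big\langle\Omega,\frac1N\sum_{j=1}^N|\nabla f(x_j/L)|^2\,\Omega\Big\rangle .
\end{equation}

A heuristic argument predicts where this mass lies. Treat the electrons as a cold fluid
of density $b$, displaced by a small vector field $\xi$. The displacement creates the
charge $-\dv(b\xi)$, whose field pulls the fluid back according to
\begin{equation}\label{eq:A}
  \ddot\xi=-\cA\xi,\qquad \cA\xi=4\pi\Pi(b\xi),
\end{equation}
where $\Pi=\nabla\Delta^{-1}\dv$ is the orthogonal projection of $L^2(\dR^3;\dR^3)$ on
gradients. Let $\cG$ be the closure of $\{\nabla f:f\in\Cc(\dR^3)\}$ for the scalar
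product $\langle\xi,\xi'\rangle_b=\int b\,\xi\cdot\xi'$. Then $\cA$ is a bounded
non-negative operator on $\cG$, and the predicted frequencies form the spectrum of
\[
  W=\cA^{1/2}.
\]
An eigenvector $\nabla u$ of $W$ with eigenvalue $\omega$ corresponds to a solution of
\begin{equation}\label{eq:plasmonic}
  \dv\big(\epsilon(x,\omega)\nabla u\big)=0,\qquad
  \epsilon(x,\omega)=1-\frac{4\pi b(x)}{\omega^2},
\end{equation}
in which $\epsilon$ is the Drude permittivity. For a body~\eqref{eq:body}, the solutions
with $\omega<\wpl$ are the \emph{surface plasmons}. A ball has the Mie
frequencies~\cite{Mie} $\wpl\sqrt{\ell/(2\ell+1)}$, $\ell\geq1$. They tend to
$\wpl/\sqrt2$, the frequency predicted for a flat surface by Ritchie~\cite{Ritchie} and
observed in~\cite{PS}.

There is a large mathematical literature on~\eqref{eq:plasmonic}, see for
instance~\cite{Grieser,AMRZ}, which takes the permittivity as given. In physics, the
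passage from~\eqref{eq:H} to~\eqref{eq:plasmonic} relies on the random phase
approximation of Bohm and Pines~\cite{BP}, on density functional
approximations~\cite{Brack}, or on clustering hypotheses~\cite{Martin}. Sum
rules~\cite{BE} give a mean frequency, but do not show that the spectrum concentrates.
On the rigorous side, the random phase approximation has been justified in the
mean-field regime~\cite{CHN1}, and as an energy upper bound for a weakly interacting
dense gas in the thermodynamic limit~\cite{BLPS}. Plasmons have been constructed for
effective quasi-bosonic Hamiltonians~\cite{Benedikter,CHN2}, and for the linearized
Hartree and Hartree--Fock equations~\cite{NY,Dan}. Christiansen, Hainzl and
Nam~\cite{CHN2} state their derivation from first principles as an open goal. All these
rigorous works concern homogeneous systems, which have no surface. Finally, the
modulated energy method~\cite{Serfaty,GP} derives the pressureless Euler--Poisson
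system. It describes motions of macroscopic amplitude, whereas a plasmon has an energy of
order one, shared by all the electrons.

The aim of this paper is to derive surface plasmons and their quantization
from~\eqref{eq:H}, for every shape and every density. To our knowledge this was open
even for a ball. We take our starting point from Chafa\"i, Ferr\'e and
Stoltz~\cite{CFS}. They show that a classical Coulomb gas with quadratic confinement
factorizes into a Gaussian barycenter and an independent shape, so that constraining a
linear function of the positions only translates the cloud. Section~\ref{sec:quadratic}
recalls the quantum version of this fact, which produces one exact resonance. In
Section~\ref{sec:shifts} we let the translation vary on the scale of the droplet, and
show that the factorization survives in an approximate form. We deduce the Drude model in
Section~\ref{sec:response}, and the free Bose field in Section~\ref{sec:quantization}.
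Section~\ref{sec:examples} gives examples. All proofs are in the appendices.

\subsection*{Notation}
We write $\langle F\rangle=\langle\Omega,F\Omega\rangle$, $x_{ij}=x_i-x_j$ and
$\|\chi\|_+=\|(K+1)^{1/2}\chi\|$. Operator inequalities hold in the sense of forms. The
symbol $\lesssim$ hides a constant which may depend on $b$, on the test functions and on
the radius $R$ below, but not on $N$ or on the cutoff $r$ used later. We set
\[
  Y(x)=\frac{\ee^{-|x|}}{|x|},\qquad \nu=\sum_{j=1}^N\delta_{x_j}-b_L,\qquad
  \|\nu\|_*^2=\int\frac{|\widehat\nu(q)|^2}{|q|^2(1+|q|^2)^2}\,\dd q,
\]
and we count electrons with
\[
  \cN_x=\#\{j:|x_j-x|\leq1\},\qquad n_R=1+\#\{j\geq2:|x_{1j}|\leq R\}.
\]
Translations are denoted by $(\tau_yw)(x)=w(x+y)$.

We use four standard facts. The first is the localization formula: for $F$ real, bounded
and Lipschitz and for $\chi\in H^2$, neither of which needs any symmetry,
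\begin{equation}\label{eq:IMS}
  \langle F\chi,KF\chi\rangle=\mathrm{Re}\langle F^2\chi,K\chi\rangle
  +\tfrac12\langle\chi,|\nabla F|^2\chi\rangle .
\end{equation}
In particular $\langle F\Omega,KF\Omega\rangle=\frac12\langle|\nabla F|^2\rangle$, which
gives~\eqref{eq:TRK} by mollification. The second is the Lieb--Thirring
inequality~\cite{LT}: the one-body density of a normalized $\chi\in\cH_N$ satisfies
$\int\rho_\chi^{5/3}\lesssim\sum_j\|p_j\chi\|^2$. The third is the Calder\'on--Zygmund
inequality $\|\nabla^2(v*g)\|_{L^s}\leq C_s\|g\|_{L^s}$ for $1<s<\infty$. The last is
Hardy's inequality on a unit cube $\square$, uniformly in $y\in\dR^3$:
\begin{equation}\label{eq:Hardy}
  \int_\square\frac{|w(x)|^2}{|x-y|^2}\,\dd x\lesssim\|w\|_{H^1(\square)}^2 .
\end{equation}

\section{From shifting to oscillating: quadratic confinement with a linear statistic}
\label{sec:quadratic}

This section treats the case in which the background is replaced by a quadratic
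potential and $f(x)=e\cdot x$ with $|e|=1$. The statement is not new. It is a form of
Kohn's theorem~\cite{Kohn,BJH}, and its proof in Appendix~\ref{sec:proofquad} is the
factorization of~\cite[Lemma~A.2]{CFS}, see also~\cite{CL}. It serves as the pattern for
our results.

\begin{theorem}[Rigid shifts]\label{th:Kohn}
  Let $\omega_0>0$ and replace $V$ by
  $\sum_{i<j}v(x_{ij})+\frac12\omega_0^2\sum_j|x_j|^2$. Set
  $Q=N^{-1/2}\sum_je\cdot x_j$ and $J=N^{-1/2}\sum_je\cdot p_j$. Then
  $KQ\Omega=\omega_0Q\Omega$ and, for all $s,s',t\in\dR$,
  \[
    \big\langle\ee^{-\ii s'J}\Omega,\ee^{-\ii tK}\ee^{-\ii sJ}\Omega\big\rangle
    =\exp\Big(-\frac{\omega_0}4(s^2+s'^2)+\frac{\omega_0}2ss'\ee^{-\ii t\omega_0}\Big).
  \]
\end{theorem}

Inside a uniformly charged ball, the potential is quadratic with $\omega_0^2=\wpl^2/3$.
Thus the first Mie resonance is a rigid motion of the cloud. The higher resonances of the
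ball deform the cloud, and so do in general those of other bodies. The next section shows
that this deformation has no effect in the limit.

\section{A general shifting framework}\label{sec:general}

We now return to~\eqref{eq:H}, with a general background $b$.

\subsection{Slowly varying shifts}\label{sec:shifts}

For $f\in\Cc(\dR^3)$ and $\psi=\nabla f_N$, we define the current and the associated
shift by
\[
  J(f)=\ii[H,Q(f)]=\frac12\sum_{j=1}^N\big(\psi(x_j)\cdot p_j+p_j\cdot\psi(x_j)\big),
  \qquad U_f=\ee^{-\ii J(f)},\qquad\Psi_f=U_f\Omega .
\]
The unitary $U_f$ moves every electron along the time-one flow of $\psi$. The
displacement is of order $N^{-1/2}$, as in Theorem~\ref{th:Kohn}, and the strain is of
order $L^{-5/2}$. The displaced background charge creates the potential
\[
  \cS f=-\dv\big(v*(b\nabla f)\big),\qquad\text{which satisfies}\qquad
  \nabla\cS f=\cA\nabla f .
\]
By the Calder\'on--Zygmund inequality, $\cS f\in\cC$. The following estimate replaces the
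exact factorization. It is proved in Appendix~\ref{sec:proofeq}.

\begin{theorem}[Approximate factorization]\label{th:eq}
  For every $f\in\Cc(\dR^3)$, the vector $Q(f)\Omega$ is in the domain of $K^2$ and
  \[
    \big\|(K+1)^{-1}K^2\Phi(f)-(K+1)^{-1}\Phi(\cS f)\big\|\lesssim L^{-1/10}.
  \]
\end{theorem}

In words, Newton's equation closes on linear statistics. The exact equation contains one
more term, the microscopic stress tested against the strain, which vanishes for a rigid
shift. It is a sum of $N$ contributions of size $L^{-5/2}$, so it could be as large as
$L^{1/2}$. Proving that it is small would require information on the phase of the gas. We
prove instead that it is slow, in the sense that it is almost annihilated by the factor
$K^{1/2}$ in $\Phi$.

\subsection{Linear response}\label{sec:response}

Let $\mu_f$ be the spectral measure of $W$ in the vector $\nabla f\in\cG$. The results of
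this subsection are proved in Appendix~\ref{sec:proofresponse}.

\begin{theorem}[From shifting to the Drude model]\label{th:Drude}
  For every $f\in\Cc(\dR^3)$, the measures $\mu_{N,f}$ converge weakly to $\mu_f$ as
  $N\to\infty$, together with their moments of order at most two. In particular, for
  $\mathrm{Im}\,z>0$,
  \begin{equation}\label{eq:response}
    \lim_{N\to\infty}\int\frac{\mu_{N,f}(\dd\omega)}{\omega^2-z^2}
    =\big\langle\nabla f,(\cA-z^2)^{-1}\nabla f\big\rangle_b .
  \end{equation}
\end{theorem}

On the left of~\eqref{eq:response} is the exact susceptibility of the droplet at
frequency $z$. The right hand side is the macroscopic one. Indeed, if
$\xi=(\cA-z^2)^{-1}\nabla f$, then $-z^2\xi=\nabla u$, where the total potential
$u=f-4\pi\Delta^{-1}\dv(b\xi)$ solves $\dv(\epsilon(\cdot,z)\nabla u)=\Delta f$.

\begin{corollary}[Surface plasmons]\label{co:surface}
  Let $b$ be as in~\eqref{eq:body}, with $D$ a bounded open set with smooth boundary.
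  Let $u$ be a Lipschitz solution of~\eqref{eq:plasmonic} with $\omega=\omega_0>0$, which
  vanishes at infinity and has $\nabla u\in L^2$. If $f\in\Cc(\dR^3)$ coincides with $u$
  on $D$, then $\mu_{N,f}$ converges weakly to $\|\nabla f\|_b^2\,\delta_{\omega_0}$ and
  \[
    \int(\omega-\omega_0)^2\,\mu_{N,f}(\dd\omega)\lesssim N^{-1/15}.
  \]
\end{corollary}

\begin{remark}[The boundary layer]
  The charge of a surface plasmon sits in a microscopic layer around the surface, whose
  structure is unknown. The proof never needs this structure. By~\eqref{eq:TRK}, the map
  $\Phi$ only sees gradients averaged over all electrons, and the layer contains a
  vanishing fraction of them.
\end{remark}

\begin{remark}[Uniform fields]\label{rk:dipole}
  Optical absorption corresponds to $f(x)=e\cdot x$. The vector $\Phi(f)$ is still
  defined, because $\Omega$ decays exponentially. Take $f_0\in\Cc$ equal to $f$ near the
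  support of $b$. By~\eqref{eq:TRK} and Lemma~\ref{le:energy}, applied to a smooth cutoff,
  $\|\Phi(f)-\Phi(f_0)\|\to0$. Hence the weak convergence and~\eqref{eq:response} also hold
  for this $f$.
\end{remark}

\subsection{Quantization}\label{sec:quantization}

Linear response concerns the absorption of a single quantum. The next theorem, proved in
Appendix~\ref{sec:proofFock}, extends the second part of Theorem~\ref{th:Kohn} and covers
any number of quanta.

\begin{theorem}[From shifting to a free Bose field]\label{th:Fock}
  For all $f,g\in\Cc(\dR^3)$ and $t\in\dR$,
  \begin{multline}\label{eq:Fock}
    \lim_{N\to\infty}\big\langle\Psi_g,\ee^{-\ii tK}\Psi_f\big\rangle\\
    =\exp\Big(-\frac14\langle\nabla f,W\nabla f\rangle_b
    -\frac14\langle\nabla g,W\nabla g\rangle_b
    +\frac12\langle\nabla g,W\ee^{-\ii tW}\nabla f\rangle_b\Big).
  \end{multline}
\end{theorem}

Consider the bosonic Fock space over the complexification of $\cG$, with Hamiltonian the
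second quantization of $W$. The right hand side of~\eqref{eq:Fock} is the matrix element
of its evolution between the coherent states of amplitudes $(W/2)^{1/2}\nabla g$ and
$(W/2)^{1/2}\nabla f$. Taking $g=f$, or $g=0$ and $t=0$, L\'evy's continuity theorem gives
the following consequence. Poisson laws of this kind are familiar from the bosonic theory
of electron energy losses~\cite{LuS}.

\begin{corollary}[Counting surface plasmons]
  Under the assumptions of Corollary~\ref{co:surface}, set
  $\lambda=\frac12\omega_0\|\nabla f\|_b^2$. The law of $K/\omega_0$ in the state $\Psi_f$
  converges to the Poisson law of mean $\lambda$. The law of $J(f)$ in the state $\Omega$
  converges to the centered Gaussian law of variance $\lambda$.
\end{corollary}

\begin{remark}[Scope]
  The results concern zero temperature and the instantaneous Coulomb interaction. They do
  not cover the static point $z=0$ in~\eqref{eq:response}, nor the variance of $Q(f)$
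  itself, since both are sensitive to a vanishing oscillator strength at very low
  frequency. We do not expect the exponents to be optimal.
\end{remark}

\section{Illustration}\label{sec:examples}

We consider bodies of the form~\eqref{eq:body}, at any density $\varrho$.

\subsection{Balls and ellipsoids}
Let $D$ be a centered ball and $P$ a harmonic polynomial, homogeneous of degree
$\ell\geq1$. Let $u=P$ in $D$, extended harmonically outside with decay at infinity. The
inner and outer normal derivatives are in the ratio $\ell:-(\ell+1)$.
Therefore~\eqref{eq:plasmonic} holds with $\omega_0^2=\wpl^2\ell/(2\ell+1)$, and
Corollary~\ref{co:surface} yields all the Mie resonances. By Remark~\ref{rk:dipole}, the
dipole polarizability of the jellium ball of radius $R_N$ satisfies, for
$\mathrm{Im}\,z>0$,
\[
  N\int\frac{\mu_{N,e\cdot x}(\dd\omega)}{\omega^2-z^2}\sim
  R_N^3\,\frac{\epsilon(z)-1}{\epsilon(z)+2},\qquad\epsilon(z)=1-\frac{\wpl^2}{z^2}.
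\]
For an ellipsoid and a principal direction $e$, we have $\Pi(\ind_De)=d_e\,e$ in $D$,
where $d_e$ is the depolarization factor. The optical absorption then concentrates at
$\wpl\sqrt{d_e}$.

\subsection{Smooth bodies}
Let $\varphi$ be a smooth eigenfunction of the Neumann--Poincar\'e operator
\[
  \varphi\mapsto\int_{\partial D}\partial_{n_x}\frac1{4\pi|x-y|}\,\varphi(y)\,\dd S(y),
\]
with eigenvalue $\lambda\in(-\frac12,\frac12)$. Its single layer potential has inner and
outer normal derivatives $(\lambda\pm\frac12)\varphi$, so that
Corollary~\ref{co:surface} applies with $\omega_0^2=\wpl^2(\frac12+\lambda)$. The operator
is compact, so these resonances can only accumulate at Ritchie's frequency
$\wpl/\sqrt2$. The set $D$ may have cavities or several components.

\appendix

\section{Proof of Theorem~\ref{th:Kohn}}\label{sec:proofquad}

Decompose $\dR^{3N}$ orthogonally into the line spanned by $(e,\ldots,e)$, on which $Q$
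is the coordinate, and its complement. The differences $x_{ij}$ do not depend on $Q$, and
permutations fix $Q$. Hence $\cH_N=L^2(\dR)\otimes\cH^\perp$ and
$H=\frac12(J^2+\omega_0^2Q^2)+H^\perp$, where $H^\perp$ acts on $\cH^\perp$. Every ground
state is the product of the Gaussian $(\omega_0/\pi)^{1/4}\ee^{-\omega_0Q^2/2}$ with a
ground state of $H^\perp$. Both claims are then the usual formulas for the harmonic
oscillator. \qed

\section{A priori estimates}\label{sec:apriori}

We start with the consequences of the energy being extensive.

\begin{lemma}[Energy]\label{le:energy}
  We have
  \begin{equation}\label{eq:energy}
    \sum_jp_j^2+\sum_{i\neq j}Y(x_{ij})+\|\nu\|_*^2\lesssim K+N .
  \end{equation}
  Moreover, for every $g\in L^{5/2}(\dR^3)$ there is a sequence $\varepsilon_N\to0$ such
  that
  \begin{equation}\label{eq:meanfield}
    \pm\Big(\frac1N\sum_jg(x_j/L)-\int gb\Big)\leq\varepsilon_N(K+1).
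  \end{equation}
\end{lemma}

\begin{proof}
  The function $v-Y$ equals $1$ at the origin and has Fourier transform
  $4\pi/(|q|^2(1+|q|^2))$. Since $Y*b_L\leq4\pi\|b\|_\infty$, we get
  $V\geq\sum_{i<j}Y(x_{ij})+c\|\nu\|_*^2-CN$ with $c>0$. It remains to check that
  $E\lesssim N$. By Lieb's variational principle~\cite{Lieb}, every one-body operator
  $0\leq\gamma\leq1$ of trace $N$ satisfies
  \[
    E\leq\tfrac12\mathrm{Tr}(p^2\gamma)
    +\tfrac12\iint v(x-y)(\rho_\gamma-b_L)(x)(\rho_\gamma-b_L)(y)\,\dd x\,\dd y .
  \]
  Fix a real normalized $w\in\Cc$, set $w_{y,q}(x)=\ee^{\ii q\cdot x}w(x-y)$, and let $B$
  be the centered ball of volume $(2\pi)^3\|b\|_\infty$. In a fixed spin state, take
  \[
    \gamma=\frac1{|B|}\int_B\int_{\dR^3} b_L(y)\,|w_{y,q}\rangle\langle w_{y,q}|\,\dd y\,\dd q .
  \]
  Then $0\leq\gamma\leq1$, $\rho_\gamma=b_L*w^2$ and $\mathrm{Tr}(p^2\gamma)\lesssim N$.
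  As $|1-\widehat{w^2}(q)|\lesssim|q|$, the Coulomb term is
  $\lesssim\|b_L\|_{L^2}^2\lesssim N$. This proves~\eqref{eq:energy}.

  For $g\in\Cc$, Plancherel's identity gives
  \begin{equation}\label{eq:duality}
    \Big|\int g(\cdot/L)\,\dd\nu\Big|\lesssim\|\nu\|_*\,
    \big\|\nabla\big(g(\cdot/L)\big)\big\|_{H^2},
  \end{equation}
  with an absolute constant. The last norm is $O(L^{1/2})$, so~\eqref{eq:meanfield} holds
  with $\varepsilon_N=O(L^{-1})$. For any $g\in L^{5/2}$, the H\"older and Lieb--Thirring
  inequalities and~\eqref{eq:energy} give
  $N^{-1}\sum_j|g|(x_j/L)\leq C\|g\|_{L^{5/2}}(K+1)$. We conclude by density.
\end{proof}

The next lemma is a quantum version of the isotropic averaging argument for classical
Coulomb gases, which goes back to Lieb and was developed by Lebl\'e and Thoma,
see~\cite{Thoma} and the references there.

\begin{lemma}[Extracting one electron]\label{le:one}
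  There is a constant $C$ such that, on $L^2(\dR^3;\dC^2)\otimes\cH_{N-1}$,
  \begin{equation}\label{eq:one}
    \frac12p_1^2+\sum_{j\geq2}Y(x_{1j})\leq K+C .
  \end{equation}
\end{lemma}

\begin{proof}
  Write $H=\frac12p_1^2+H'+\cV(x_1)$, where $H'$ acts on the electrons $2,\ldots,N$ and
  $\cV(x)=\sum_{j\geq2}v(x-x_j)-\phi(x)$. Set $C_0=4\pi\|b\|_\infty$. Since
  $\Delta\cV\leq C_0$,
  \begin{equation}\label{eq:Newton}
    \frac1{4\pi t^2}\int_{|y|=t}\cV(x+y)\,\dd S(y)\leq\cV(x)+\frac{C_0t^2}6 .
  \end{equation}
  Let $E'=\inf_x\inf\mathrm{spec}(H'+\cV(x))$ and $A_x=H'+\cV(x)-E'\geq0$ on $\cH_{N-1}$.
  The function $Y/4\pi$ is a probability density, and $v-v*Y/4\pi=Y$. Averaging the
  inequality $A_y\geq0$ against $Y(x-y)\,\dd y/4\pi$, we obtain
  \begin{equation}\label{eq:Ax}
    A_x\geq\sum_{j\geq2}Y(x-x_j)-C_0 .
  \end{equation}
  It therefore suffices to prove that $E\leq E'+C$.

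  Choose $x$ and a normalized $\chi\in\cH_{N-1}$ with $\langle\chi,A_x\chi\rangle\leq1$.
  By~\eqref{eq:Ax} there is $\delta>0$, depending only on $C_0$, such that the mean number
  of electrons of $\chi$ in $B(x,2\delta)$ is at most $1/2$. Let $\zeta\geq0$ be smooth,
  equal to $1$ on $B(x,\delta)$ and supported in $B(x,2\delta)$. Set
  \[
    F=\frac\pi2\min\Big(1,\sum_{j\geq2}\zeta(x_j)\Big),\qquad\chi'=\chi\cos F .
  \]
  Then $\|\chi'\|^2\geq1/2$, and $\chi'$ vanishes when an electron lies in $B(x,\delta)$.
  The localization formula for the partition $(\cos F,\sin F)$ and $A_x\geq0$ give
  $\langle\chi',A_x\chi'\rangle\leq1+\frac12\langle\chi,|\nabla F|^2\chi\rangle\lesssim1$.
  Let $w$ be a fixed smooth normalized orbital, supported in $B(x,\delta)$ and radial
  around $x$. The $N$ terms of the antisymmetrization of $w\otimes\chi'$ have disjoint
  supports, so antisymmetrizing does not change the energy. By~\eqref{eq:Newton},
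  \[
    E\leq\frac12\|\nabla w\|^2+E'+\frac{\langle\chi',A_x\chi'\rangle}{\|\chi'\|^2}
    +\frac{C_0\delta^2}6\leq E'+C.\qedhere
  \]
\end{proof}

For $R\geq1$ and $|y|\leq R$, we set
$S_{R,y}=\sum_{j\geq2}\ind_{|x_{1j}-y|\leq R}\,|x_{1j}-y|^{-2}$.

\begin{lemma}[Local moments]\label{le:moments}
  Uniformly in $x\in\dR^3$ and $|y|\leq R$:
  \begin{enumerate}
  \item[(a)] $\cN_x\lesssim K+1$ on $\cH_N$;
  \item[(b)] $\|p_1\Omega\|+\|p_1^2\Omega\|\lesssim1$;
  \item[(c)] $\langle n_RS_{R,y}\rangle\lesssim1$, and $n_4^{-1}S_{1,0}\lesssim K+1$ on $\cH_N$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (a) Let $\chi\in\cH_N\cap H^2$ and $M=\sup_x\|\cN_x\chi\|<\infty$. Take a smooth $\zeta$
  with values in $[0,1]$, equal to $1$ on $B(x,1)$ and supported in $B(x,2)$.
  Apply~\eqref{eq:one}, written for the electron $j$, to $\zeta(x_j)\chi$, and sum over
  $j$. Using~\eqref{eq:IMS} and covering $B(x,2)$ by unit balls, we find
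  \[
    \langle\chi,\cN_x(\cN_x-1)\chi\rangle\lesssim
    \sum_j\langle\zeta(x_j)\chi,(K+C)\zeta(x_j)\chi\rangle\lesssim M\|(K+1)\chi\| .
  \]
  The supremum over $x$ gives $M\lesssim\|(K+1)\chi\|$. Thus $\cN_x^2\lesssim(K+1)^2$, and
  the square root is operator monotone.

  (b) The first bound is~\eqref{eq:one} applied to $\Omega$. Let $\tau_y$ act on $x_1$.
  Since $K\Omega=0$,
  \[
    \langle(\tau_y-1)\Omega,K(\tau_y-1)\Omega\rangle
    =\langle\tau_y\Omega,K\tau_y\Omega\rangle=\langle\cV(x_1-y)-\cV(x_1)\rangle .
  \]
  By~\eqref{eq:Newton}, the average of this quantity over $|y|=t$ is at most $C_0t^2/6$.
  By~\eqref{eq:one}, the average of $\|p_1(\tau_y-1)\Omega\|^2$ is then $\lesssim t^2$. We
  divide by $t^2$ and let $t\to0$.

  (c) Let $\tilde n=1+\sum_{j\geq2}\zeta(x_{1j})^2$, where now $\zeta=1$ on $B(0,R)$ and
  $\zeta$ is supported in $B(0,R+1)$. Then
  \[
    n_R\leq\tilde n\leq n_{R+1},\qquad\tilde n-1\lesssim\sum_{j\geq2}Y(x_{1j}),\qquad
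    |\nabla\tilde n|^2\lesssim\tilde n\,n_{R+1}.
  \]
  We apply~\eqref{eq:one} and~\eqref{eq:IMS} to $\Omega$, then to $\tilde n^{1/2}\Omega$,
  then to $\tilde n\Omega$. This gives in turn, for every $R$, the bounds
  $\langle n_R\rangle\lesssim1$, $\langle n_R^2\rangle\lesssim1$ and
  $\|n_R\nabla_1\Omega\|\lesssim1$.

  Now freeze $x_2,\ldots,x_N$ and tile the space of $x_1$ by unit cubes. Let $M_\square$
  be the number of $j\geq2$ with $\mathrm{dist}(x_j,\square)\leq2R$. For $x_1\in\square$ we
  have $n_R\leq1+M_\square\leq n_{2R+2}$, and~\eqref{eq:Hardy} gives
  \[
    \int_\square S_{R,y}|\chi|^2\,\dd x_1\lesssim M_\square\|\chi\|^2_{H^1(\square)} .
  \]
  Multiplying by $1+M_\square$ and summing, we get
  $\langle n_RS_{R,y}\rangle\lesssim\|n_{2R+2}\Omega\|^2+\|n_{2R+2}\nabla_1\Omega\|^2\lesssim1$.
  Dividing instead by $1+M_\square$, with $R=1$, we get $n_4^{-1}S_{1,0}\lesssim1+p_1^2$, and we
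  conclude with~\eqref{eq:one}.
\end{proof}

\section{Proof of Theorem~\ref{th:eq}}\label{sec:proofeq}

The proof has four steps. We first write the exact equation of motion. We then regularize
the stress at a small scale $r$, and bound the oscillator strength of its potential and
kinetic parts. The last step estimates what was removed. Throughout,
\[
  \psi=\nabla f_N,\qquad h=\nabla^2f_N,\qquad\cD=\sum_j\psi(x_j)\cdot\nabla_j,\qquad
  a=L^{-5/2},\qquad r=L^{-3/5}.
\]
Note that $|\nabla^m\psi|\lesssim N^{-1/2}L^{-m}$ for $m\geq0$, so that $|h|\lesssim a$.

\subsection*{Step 1: the equation of motion}
We have $Q(f)\Omega\in H^2$ and $KQ(f)\Omega=-\ii J(f)\Omega\in H^1$. Commuting $J(f)$ with
$H$ gives
\begin{equation}\label{eq:motion}
  K^2Q(f)\Omega=\Big(\cD V-\sum_jp_j\cdot h(x_j)p_j+\frac14\sum_j\Delta^2f_N(x_j)\Big)\Omega .
\end{equation}
This holds in the sense of distributions, since $V\nabla\Omega\in L^2$ and
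$\Omega\nabla V\in L^1_{\mathrm{loc}}$ by Hardy's inequality. The right hand side is in
$L^2$, because $|\cD V|\leq C_N(1+\sum_{i<j}|x_{ij}|^{-1})$. Hence $J(f)\Omega$ is in the
domain of $K$.

Let $\theta$ be smooth and radial, equal to $1$ on $B(0,\frac12)$ and supported in
$B(0,1)$. We split
\[
  v^\sh=\theta v,\qquad v^\lo=v-v^\sh,\qquad v^\co=\theta(\cdot/r)v,\qquad v^\md=v^\sh-v^\co .
\]
Then $v^\lo$ is smooth, with Fourier transform $4\pi\widehat\sigma(q)/|q|^2$ for some
$\sigma\in\Cc$. Define $\kappa(x,y)=(\psi(x)-\psi(y))\cdot\nabla v(x-y)$, and likewise
$\kappa^\lo$, $\kappa^\sh$, $\kappa^\md$, $\kappa^\co$. Since $\nabla v$ is odd,
\[
  \psi(x)\cdot\nabla\phi(x)=\int\kappa(x,y)b_L(y)\,\dd y-(\cS f)_N(x).
\]
As $\kappa^\lo$ vanishes on the diagonal, it follows that
\begin{equation}\label{eq:DV}
  \cD V=Q(\cS f)+\cR-\sum_jw(x_j)+\sum_{i<j}\kappa^\sh(x_i,x_j)+\text{constant},
\end{equation}
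where
\[
  \cR=\frac12\iint\kappa^\lo\,\dd\nu\,\dd\nu,\qquad w(x)=\int\kappa^\sh(x,y)b_L(y)\,\dd y .
\]
Finally we introduce the difference quotients
\[
  D_\alpha=\frac{\tau_{re_\alpha}-1}{\ii r}=M_\alpha p_\alpha,\qquad
  M_\alpha=\int_0^1\tau_{tre_\alpha}\,\dd t,\qquad\alpha=1,2,3 .
\]
Up to a multiple of $\Omega$, equation~\eqref{eq:motion} now reads
\begin{equation}\label{eq:split}
  K^2Q(f)\Omega=\big(Q(\cS f)+T_{\mathrm{pot}}-T_{\mathrm{kin}}+T_{\mathrm{sing}}\big)\Omega,
\end{equation}
where, with $(\cdot)_j$ denoting the action on the electron $j$,
\begin{align*}
  T_{\mathrm{pot}}&=\cR+\sum_j\big(\tfrac14\Delta^2f_N-w\big)(x_j)+\sum_{i<j}\kappa^\md(x_i,x_j),
  \qquad T_{\mathrm{kin}}=\sum_{j,\alpha,\beta}(D_\alpha^*h_{\alpha\beta}D_\beta)_j,\\
  T_{\mathrm{sing}}&=\sum_{i<j}\kappa^\co(x_i,x_j)
  -\sum_{j,\alpha,\beta}\big(p_\alpha(h_{\alpha\beta}-M_\alpha^*h_{\alpha\beta}M_\beta)p_\beta\big)_j .
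\end{align*}

\subsection*{Step 2: the potential stress}
We show that
\begin{equation}\label{eq:pot}
  \|K^{1/2}T_{\mathrm{pot}}\Omega\|^2=\tfrac12\langle|\nabla T_{\mathrm{pot}}|^2\rangle
  \lesssim Na^2r^{-2}.
\end{equation}
We have $|\nabla_x\kappa^\sh|\lesssim a|x-y|^{-2}\ind_{|x-y|\leq1}$. Hence
$|\nabla w|\lesssim a$, and the one-body term contributes $O(Na^2)$. The same bound holds
for $\nabla_x\kappa^\md$, which in addition vanishes for $|x-y|<r/2$. By Cauchy--Schwarz,
\[
  \Big|\nabla_1\sum_{i<j}\kappa^\md(x_i,x_j)\Big|^2
  \lesssim a^2r^{-2}\Big(\sum_{j\geq2}\frac{\ind_{|x_{1j}|\leq1}}{|x_{1j}|}\Big)^2
  \leq a^2r^{-2}n_1S_{1,0}.
\]
By Lemma~\ref{le:moments}(c), this term contributes $O(Na^2r^{-2})$.

It remains to treat $\cR$. We have $\nabla_j\cR=G[\nu](x_j)$, where
$G[\nu'](x)=\nabla_x\int\kappa^\lo(x,y)\,\nu'(\dd y)$. We need a commutator estimate of
the type used in~\cite{LS,Serfaty}: for every compactly supported distribution $\nu'$,
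\begin{equation}\label{eq:comm}
  \|G[\nu']\|_{H^4}\lesssim a\|\nu'\|_* .
\end{equation}
To prove it, write $\psi(x)=\int\tilde\psi(k)\ee^{\ii k\cdot x}\dd k$, and note that
$\int|k|(1+|k|)^6|\tilde\psi(k)|\,\dd k\lesssim a$. Set
$\vartheta(q)=4\pi\widehat\sigma(q)q/|q|^2$. The Fourier transform at $q+k$ of
\[
  x\mapsto\int(\ee^{\ii k\cdot x}-\ee^{\ii k\cdot y})\nabla v^\lo(x-y)\,\nu'(\dd y)
\]
is $\ii(\vartheta(q)-\vartheta(q+k))\widehat{\nu'}(q)$. Moreover,
\[
  (1+|q+k|)^4\,|q+k|\,|\vartheta(q)-\vartheta(q+k)|
  \lesssim\frac{|k|(1+|k|)^6}{|q|(1+|q|^2)} .
\]
For $|q|\geq2|k|$ this follows from the mean value theorem and the rapid decay of
$\widehat\sigma$ and $\nabla\widehat\sigma$. For $|q|\leq2|k|$ it follows from
$|\vartheta(q)|\lesssim1/|q|$. Plancherel's identity and integration in $k$
yield~\eqref{eq:comm}.

Let $\mathfrak g^2=\sum_{m\leq4}|\nabla^mG[\nu]|^2$. Sobolev's inequality on the balls
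$B(x_j,1)$ gives
\begin{equation}\label{eq:Sob}
  \sum_j|\nabla_j\cR|^s\lesssim\int\cN_x\,\mathfrak g(x)^s\,\dd x,\qquad s=1,2 .
\end{equation}
For fixed $x$, let $F$ be a component of $\nabla^mG[\nu](x)$, seen as a function of the
configuration. Lemma~\ref{le:moments}(a) and~\eqref{eq:IMS} give
$\langle\cN_xF^2\rangle\lesssim\langle F^2\rangle+\sum_j\langle|\nabla_jF|^2\rangle$. A
derivative of $F$ in $x_j$ is obtained by replacing $\nu$ with a first derivative of
$\delta_{x_j}$, whose norm $\|\cdot\|_*$ is a finite constant. We integrate in $x$ and
use~\eqref{eq:comm} and~\eqref{eq:energy} to get
\[
  \langle|\nabla\cR|^2\rangle\lesssim a^2\big(\langle\|\nu\|_*^2\rangle+N\big)\lesssim Na^2 .
\]
This proves~\eqref{eq:pot}.

\subsection*{Step 3: the kinetic stress}
Let $k\in\dR^3$ and $|y|\leq2r$. Consider the one-body unitary
$t=\ee^{\ii k\cdot x}\tau_y$ and $X=\sum_jt_j$. We claim that
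\begin{equation}\label{eq:Weyl}
  \|K^{1/2}X\Omega\|^2\lesssim N(|k|^2+r).
\end{equation}
Write $\Delta_yg=g(\cdot+y)+g(\cdot-y)-2g$. Since $K\Omega=0$, expanding the commutators
gives
\begin{multline}\label{eq:double}
  \|K^{1/2}X\Omega\|^2+\|K^{1/2}X^*\Omega\|^2=\langle[X^*,[H,X]]\rangle\\
  =N|k|^2-\sum_j\langle\Delta_y\phi(x_j)\rangle
  +\sum_{i\neq j}\Big(\langle\Delta_yv(x_{ij})\rangle
  -\langle t_i\Omega,\Delta_yv(x_{ij})\,t_j\Omega\rangle\Big).
\end{multline}
Here we used $[t^*,[\frac12p^2,t]]=|k|^2$ and $[t^*,[g,t]]=\Delta_yg$ for a function $g$,
as well as $[t_i^*,[v(x_{ij}),t_j]]=-t_i^*\Delta_yv(x_{ij})t_j$ for $i\neq j$.

The Calder\'on--Zygmund inequality gives $\|\Delta_y\phi\|_{L^{5/2}}\lesssim r^2N^{2/5}$,
while $\|\rho_\Omega\|_{L^{5/3}}\lesssim N^{3/5}$. The term with $\phi$ is therefore
$O(Nr^2)$.

Consider the contribution of $v^\lo$ to the last sum. We may add the terms $i=j$, which
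vanish. The Fourier transform of $\Delta_yv^\lo$ is bounded in modulus by a constant times
$r^2\widehat Z$, where $Z(x)=\ee^{-2|x|}$ and $\widehat Z(q)=16\pi(4+|q|^2)^{-2}$. Hence
\begin{multline*}
  \Big|\sum_{i,j}\langle t_i\Omega,\Delta_yv^\lo(x_{ij})t_j\Omega\rangle\Big|
  \lesssim r^2\int\widehat Z(q)\Big\|\sum_j\ee^{-\ii q\cdot x_j}t_j\Omega\Big\|^2\dd q\\
  \lesssim r^2\sum_{i,j}\langle t_i\Omega,Z(x_{ij})t_j\Omega\rangle
  \lesssim r^2\sum_{i,j}\langle Z(x_{ij})\rangle\lesssim Nr^2 .
\end{multline*}
We used Cauchy--Schwarz, the bounds $Z(\cdot\pm y)\lesssim Z\lesssim Y$,
and~\eqref{eq:energy}. The same argument applies with $t_j$ replaced by $1$.

For $v^\sh$, we distinguish $|x|\geq4r$, where $|\Delta_yv^\sh|\lesssim r^2|x|^{-3}$, from
$|x|\leq4r$, where we bound the three terms separately. In both cases,
\[
  |\Delta_yv^\sh(x)|\lesssim r\sum_{m\in\{-1,0,1\}}\frac{\ind_{|x+my|\leq6}}{|x+my|^2}.
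\]
By Cauchy--Schwarz, the contribution of $v^\sh$ to~\eqref{eq:double} is
$\lesssim Nr\sup_{|y'|\leq4}\langle S_{6,y'}\rangle$, which is $\lesssim Nr$ by
Lemma~\ref{le:moments}(c). This proves~\eqref{eq:Weyl}.

Now write $h(x)=\int\tilde h(k)\ee^{\ii k\cdot x}\dd k$, with
$\int(1+L|k|)|\tilde h(k)|\,\dd k\lesssim a$. The operator
$r^2D_\alpha^*\ee^{\ii k\cdot x}D_\beta$ is a sum of four unitaries of the form $t$, up to
phases. Since $L^{-2}\leq r$, the triangle inequality and~\eqref{eq:Weyl} give
\begin{equation}\label{eq:kin}
  \|K^{1/2}T_{\mathrm{kin}}\Omega\|\lesssim aN^{1/2}r^{-3/2}.
\end{equation}

\subsection*{Step 4: the singular terms}
Let $\chi\in\cH_N\cap H^1$. We have
$|\kappa^\co(x,y)|\lesssim ar|x-y|^{-2}\ind_{|x-y|\leq1}$. By Cauchy--Schwarz and
Lemma~\ref{le:moments}(c),
\[
  \Big|\Big\langle\chi,\sum_{i<j}\kappa^\co(x_i,x_j)\Omega\Big\rangle\Big|
  \lesssim Nar\,\langle\chi,n_4^{-1}S_{1,0}\chi\rangle^{1/2}\langle n_4S_{1,0}\rangle^{1/2}
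  \lesssim Nar\|\chi\|_+ .
\]
Next, $1-M_\alpha$ and $1-M_\alpha^*$ have norm at most $r$ from $H^1(\dR^3)$ to
$L^2(\dR^3)$. Therefore $h_{\alpha\beta}-M_\alpha^*h_{\alpha\beta}M_\beta$ has norm
$\lesssim ar$ between the same spaces. The second term of $T_{\mathrm{sing}}$ thus
contributes at most a constant times
\[
  Nar\,\|p_1\chi\|\big(\|p_1\Omega\|+\|p_1^2\Omega\|\big)\lesssim Nar\|\chi\|_+,
\]
by~\eqref{eq:one} and Lemma~\ref{le:moments}(b). Altogether,
\begin{equation}\label{eq:sing}
  \|(K+1)^{-1/2}T_{\mathrm{sing}}\Omega\|\lesssim Nar .
\end{equation}
We apply $(K+1)^{-1}(2K)^{1/2}$ to~\eqref{eq:split}, which removes the multiple of
$\Omega$. By~\eqref{eq:pot}, \eqref{eq:kin} and~\eqref{eq:sing}, the norm in
Theorem~\ref{th:eq} is
\[
  \lesssim aN^{1/2}r^{-3/2}+Nar=L^{-1}r^{-3/2}+L^{1/2}r=2L^{-1/10}. \qed
\]

\section{Proofs of Section~\ref{sec:response}}\label{sec:proofresponse}

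\begin{proof}[Proof of Theorem~\ref{th:Drude}]
  By~\eqref{eq:TRK} and~\eqref{eq:meanfield}, we have $\|\Phi(g)\|\to\|\nabla g\|_b$ for
  every $g\in\cC$. For vectors $\chi_N\in\cH_N$ and $\xi\in\cG$, we write
  $\chi_N\leadsto\xi$ when, for every $\varepsilon>0$, there is $f\in\Cc$ with
  \[
    \|\xi-\nabla f\|_b\leq\varepsilon
    \qquad\text{and}\qquad\limsup_{N\to\infty}\|\chi_N-\Phi(f)\|\leq\varepsilon .
  \]
  This relation is linear over $\dR$ and implies $\|\chi_N\|\to\|\xi\|_b$. By polarization,
  real parts of scalar products converge as well. Moreover $\Phi(g)\leadsto\nabla g$ for
  every $g\in\cC$.

  We claim that, for every real continuous function $F$ on $[0,\infty]$,
  \begin{equation}\label{eq:calculus}
    \chi_N\leadsto\xi\quad\text{implies}\quad F(K)\chi_N\leadsto F(W)\xi .
  \end{equation}
  Consider first $F(\omega)=(1+\omega^2)^{-1}$. Choose $f\in\Cc$ with
  $\|\nabla f-(1+\cA)^{-1}\xi\|_b\leq\varepsilon$. Since $(K+1)F(K)$ is bounded,
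  Theorem~\ref{th:eq} gives $\Phi(f)=F(K)\Phi(f+\cS f)+o(1)$. Therefore
  \[
    \limsup_{N\to\infty}\|F(K)\chi_N-\Phi(f)\|\leq\|\xi-(1+\cA)\nabla f\|_b
    \leq(1+\|\cA\|)\varepsilon,
  \]
  which proves~\eqref{eq:calculus} for this $F$. The claim follows for polynomials in
  $(1+\omega^2)^{-1}$ by iteration, and in general by uniform approximation.

  In particular $\int F\,\dd\mu_{N,f}=\langle\Phi(f),F(K)\Phi(f)\rangle\to\int F\,\dd\mu_f$.
  As $\mu_f$ has no mass at infinity, this is weak convergence. Next, by
  Theorem~\ref{th:eq},
  \[
    K\Phi(f)=(K+1)^{-1}\Phi(\cS f)+K(K+1)^{-1}\Phi(f)+o(1).
  \]
  Applying~\eqref{eq:calculus} to both terms, we obtain
  \begin{equation}\label{eq:KPhi}
    K\Phi(f)\leadsto(W+1)^{-1}(W^2+W)\nabla f=W\nabla f .
  \end{equation}
  This gives the convergence of the first and second moments.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co:surface}]
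  Equation~\eqref{eq:plasmonic} reads $\omega_0^2\Delta u=4\pi\dv(b\nabla f)=\Delta\cS f$.
  Both $u$ and $\cS f$ vanish at infinity, so $\cS f=\omega_0^2u$. Hence
  $W\nabla f=\omega_0\nabla f$ in $\cG$, which identifies the limit. Moreover,
  Theorem~\ref{th:eq} gives
  \[
    \int(\omega-\omega_0)^2\,\dd\mu_{N,f}
    \lesssim\big\|(K+1)^{-1}(K^2-\omega_0^2)\Phi(f)\big\|^2
    \lesssim L^{-1/5}+\|\Phi(u-f)\|^2 .
  \]
  The gradient of $u-f$ is bounded and vanishes in $D$. By~\eqref{eq:TRK}, the last term
  is at most a constant times the mean fraction of electrons outside $LD$. Set
  $\delta=L^{-2/3}$. Take $g\in\Cc(D)$ with values in $[0,1]$, equal to $1$ at distance
  more than $\delta$ from $\partial D$, and with $|\nabla^mg|\lesssim\delta^{-m}$. Then
  $\|\nabla(g(\cdot/L))\|_{H^2}^2\lesssim L/\delta$. By~\eqref{eq:duality}
  and~\eqref{eq:energy}, the fraction in question is at most
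  \[
    1-\int gb-\frac1N\Big\langle\int g(\cdot/L)\,\dd\nu\Big\rangle
    \lesssim\delta+N^{-1/2}(L/\delta)^{1/2}\lesssim L^{-2/3}.
  \]
  We conclude since $L^{-1/5}=N^{-1/15}$.
\end{proof}

\section{Proof of Theorem~\ref{th:Fock}}\label{sec:proofFock}

We show that $K$ acts on shifted ground states approximately as an Ornstein--Uhlenbeck
generator, and then integrate this relation. The argument is in the spirit of Stein's
method with approximate eigenfunctions, used for $\beta$-ensembles in~\cite{LLW}. In
Steps~1 to~3, the functions $f$ and $g$ range over a bounded subset of a
finite-dimensional subspace of $\Cc$, and $o(1)$ is uniform on this set. Limits of
quadratic expressions in $(f,g)$ are automatically uniform there.

For a vector field $\psi$, set $\mathsf j(\psi)=\frac12(\psi\cdot p+p\cdot\psi)$. We will
use the identity
\begin{equation}\label{eq:Lie}
  \ii[\mathsf j(\psi),\mathsf j(\psi')]=\mathsf j(\psi\cdot\nabla\psi'-\psi'\cdot\nabla\psi).
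\end{equation}

\subsection*{Step 1: the energy of a shift}
For $\chi,\chi'\in H^1$, the map $s\mapsto\langle U_{sf}\chi',KU_{sf}\chi\rangle$ is of
class $C^2$. To see this, change variables along the flow of $\psi=\nabla f_N$. The kinetic
energy acquires smooth coefficients, the $s$-derivatives of the pair potential are
$O(|x_{ij}|^{-1})$, and $\nabla^2\phi\in L^5$. The second derivative equals
$B(U_{sf}\chi',U_{sf}\chi)$, where $B$ is the form $-[J(f),[J(f),H]]$. We claim that
\begin{equation}\label{eq:B}
  \pm\big(B-\|W\nabla f\|_b^2\big)\leq o(1)\,(K+1).
\end{equation}
Apply~\eqref{eq:Lie} to $p_\alpha=\mathsf j(e_\alpha)$. Its first and second derivatives
along the shift are of the form $\mathsf j(\psi')$, with $\psi'$ of order $a$ and $a^2$
respectively in $C^1$. The kinetic part of $B$ is thus bounded by a constant times
$a^2\sum_j(p_j^2+1)\lesssim L^{-2}(K+1)$.

The potential part is $\cD(\cD V)$, which we compute from~\eqref{eq:DV}. The main term is
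\[
  \cD Q(\cS f)=\frac1N\sum_j(\nabla f\cdot\nabla\cS f)(x_j/L).
\]
By~\eqref{eq:meanfield}, it differs from
$\int b\,\nabla f\cdot\nabla\cS f=\|W\nabla f\|_b^2$ by $o(1)(K+1)$. Next,
$|\cD\sum_jw(x_j)|\lesssim N^{1/2}a=L^{-1}$. Since $\psi$ and $\psi\cdot\nabla\psi$ have
Lipschitz constants $O(a)$ and $O(a^2)$, we also have
$|\cD\kappa^\sh(x_i,x_j)|\lesssim a^2Y(x_{ij})$, whose sum is $\lesssim L^{-2}(K+1)$.
Finally, by~\eqref{eq:Sob} with $s=1$, \eqref{eq:comm} and~\eqref{eq:energy},
\[
  |\cD\cR|\lesssim N^{-1/2}a\Big(\int\cN_x^2\,\dd x+\|\nu\|_*^2\Big)
  \lesssim N^{-1/2}a\,(K+N)\lesssim L^{-1}(K+1).
\]
This proves~\eqref{eq:B}.

For $N$ large, the function $y(s)=\|U_{sf}\chi\|_+^2\geq0$ therefore satisfies
$y''\leq\lambda^2y$, with $\lambda^2=\|W\nabla f\|_b^2+1$. The even function $y(s)+y(-s)$
is then at most $2y(0)\cosh(\lambda s)$. Thus
\begin{equation}\label{eq:Harnack}
  \|U_{sf}\chi\|_+\leq C_1\|\chi\|_+\qquad\text{for }|s|\leq1,
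\end{equation}
where $C_1$ depends only on $b$ and on an upper bound for $\|\nabla f\|_b$.

\subsection*{Step 2: shifts almost commute}
By~\eqref{eq:Lie}, for $|s|\leq1$ we have
$U_{sf}^*J(g)U_{sf}-J(g)=\sum_j\mathsf j(\psi')_j$, where $\psi'$ and its divergence are
$O(N^{-1}L^{-1})$. Applied to $\Omega$, this operator gives a vector of norm $O(L^{-1})$.
Let $\partial_g\Psi_f$ be the derivative of $\Psi_{f+\varepsilon g}$ at $\varepsilon=0$.
Duhamel's formula yields
\begin{equation}\label{eq:derivative}
  \partial_g\Psi_f=-\ii U_f\int_0^1U_{sf}^*J(g)U_{sf}\Omega\,\dd s
  =-\ii U_fJ(g)\Omega+O(L^{-1})=-\ii J(g)\Psi_f+O(L^{-1}).
\end{equation}
Since $J(g)$ is symmetric, the derivative of
$s\mapsto\langle\Psi_{sg},\Psi_{f-g+sg}\rangle$ is $O(L^{-1})$. Hence
\begin{equation}\label{eq:overlap}
  \langle\Psi_g,\Psi_f\rangle=\langle\Omega,\Psi_{f-g}\rangle+O(L^{-1}).
\end{equation}

\subsection*{Step 3: the generator}
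Let $\chi\in\cH_N\cap H^1$ and $\chi'=U_f^*\chi$. The function
$s\mapsto\langle U_{sf}\chi',KU_{sf}\Omega\rangle$ vanishes at $s=0$, where its derivative
is $\langle\chi',-\ii KJ(f)\Omega\rangle$. Taylor's formula at $s=1$,
with~\eqref{eq:B} and~\eqref{eq:Harnack}, gives
\[
  \langle\chi,K\Psi_f\rangle=\langle\chi',-\ii KJ(f)\Omega\rangle
  +\tfrac12\|W\nabla f\|_b^2\langle\chi,\Psi_f\rangle+o(1)\|\chi\|_+ .
\]
Since $J(f)\Omega=\ii(K/2)^{1/2}\Phi(f)$, it follows from~\eqref{eq:KPhi} that
\[
  \big\|(K+1)^{-1/2}\big(KJ(f)-J(g)\big)\Omega\big\|\leq\|K\Phi(f)-\Phi(g)\|
  =\|W\nabla f-\nabla g\|_b+o(1).
\]
Combining this with~\eqref{eq:Harnack} and~\eqref{eq:derivative}, we arrive at
\begin{equation}\label{eq:generator}
  \Big|\Big\langle\chi,K\Psi_f-\partial_g\Psi_f-\tfrac12\|W\nabla f\|_b^2\Psi_f\Big\rangle\Big|
  \leq\big(C_1\|W\nabla f-\nabla g\|_b+o(1)\big)\|\chi\|_+ .
\end{equation}

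\subsection*{Step 4: integration}
Fix $f,g\in\Cc$, $\tau\geq0$ and $\varepsilon\in(0,1)$. Set $\xi_s=\ee^{-sW}\nabla f$ and
\[
  c(s)=\exp\Big(-\frac12\int_0^s\|W\xi_{s'}\|_b^2\,\dd s'\Big)
  =\exp\Big(-\frac14\langle\xi_0,W\xi_0\rangle_b+\frac14\langle\xi_s,W\xi_s\rangle_b\Big).
\]
By density, there is a $C^1$ path $(f^s)_{0\leq s\leq\tau}$ in a finite-dimensional
subspace of $\Cc$ such that $f^0=f$ and
\[
  \|\nabla f^s-\xi_s\|_b+\|\nabla\dot f^s+W\xi_s\|_b\leq\varepsilon .
\]
For $\chi\in\cH_N\cap H^1$, differentiate
$c(s)\langle\ee^{-(\tau-s)K}\chi,\Psi_{f^s}\rangle$ in $s$. We
apply~\eqref{eq:generator} to the pair $(f^s,-\dot f^s)$ and to the vector
$\ee^{-(\tau-s)K}\chi$, whose norm $\|\cdot\|_+$ is at most $\|\chi\|_+$. After
integration,
\begin{equation}\label{eq:Mehler}
  \big|\langle\chi,\ee^{-\tau K}\Psi_f\rangle-c(\tau)\langle\chi,\Psi_{f^\tau}\rangle\big|
  \leq\big(C_2\tau\varepsilon+o(1)\big)\|\chi\|_+,
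\end{equation}
where $C_2$ depends only on $b$ and $\|\nabla f\|_b$.

Take first $\chi=\Omega$. By Theorem~\ref{th:Drude},
\[
  |\langle\Omega,\Psi_{f^\tau}\rangle-1|^2\leq\|J(f^\tau)\Omega\|^2
  \longrightarrow\tfrac12\langle\nabla f^\tau,W\nabla f^\tau\rangle_b .
\]
We let $N\to\infty$, then $\varepsilon\to0$, then $\tau\to\infty$ in~\eqref{eq:Mehler}.
Since $\langle\xi_\tau,W\xi_\tau\rangle_b\to0$, we find that
$\langle\Omega,\Psi_f\rangle\to\exp(-\frac14\langle\nabla f,W\nabla f\rangle_b)$ for every
$f\in\Cc$.

Take next $\chi=\Psi_g$, for which $\|\chi\|_+\lesssim1$ by~\eqref{eq:Harnack}. We
use~\eqref{eq:overlap} and the previous limit, and let $N\to\infty$ and then
$\varepsilon\to0$. This gives
\[
  \lim_{N\to\infty}\langle\Psi_g,\ee^{-\tau K}\Psi_f\rangle
  =c(\tau)\exp\Big(-\frac14\langle\xi_\tau-\nabla g,W(\xi_\tau-\nabla g)\rangle_b\Big),
\]
which is~\eqref{eq:Fock} with $\ii t$ replaced by $\tau\geq0$. The functions
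$\tau\mapsto\langle\Psi_g,\ee^{-\tau K}\Psi_f\rangle$ are holomorphic for
$\mathrm{Re}\,\tau>0$. On $\mathrm{Re}\,\tau\geq0$ they are bounded by $1$ and Lipschitz,
with constant $\|\Psi_g\|_+\|\Psi_f\|_+\lesssim1$. By the Arzel\`a--Ascoli theorem and the
identity theorem, the convergence extends to the closed half-plane, and in particular to
$\tau=\ii t$. \qed

\end{document}
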